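\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}[1]{\dot F^{-1,#1}_{\infty}}
\newcommand{\BB}[1]{\dot B^{-1,#1}_{\infty}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diva}{div}

\begin{document}
\title{\textsc{Ill-posedness of the Navier--Stokes equations\\ at every initial datum in $\FF{q}(\R^3)$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
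Let $q>2$, and let $u_0$ be any divergence-free field in the closure of the smooth fields in $\FF q(\R^3)$; the case $u_0=0$ is allowed. We show that the Navier--Stokes equations have infinitely many global solutions with datum $u_0$ which are smooth for $t>0$ and strongly continuous in $\FF q$. Solutions with datum $u_0$ can also follow any prescribed smooth flow after an arbitrarily short time. They obey $\|u(t)\|_{L^\infty}=O(\omega(t)t^{-1/2})$ for any given nondecreasing $\omega\ge t^{1/4}$ with $\int_0^1\omega^2\,dt/t=\infty$. This condition is exact, since uniqueness holds when the integral converges. We also prove norm inflation in $\FF q(\R^3)$ for $1<q<2$, so the Koch--Tataru space is the only well-posed member of the scale $1<q<\infty$.
\end{abstract}
{\small\noindent\textbf{Keywords:} Navier--Stokes equations; Triebel--Lizorkin space; non-uniqueness; norm inflation; Riesz product.}

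\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_tu-\Delta u+\diva(u\otimes u)+\nabla p=0,\\
&\diva u=0,\\
&u(x,0)=u_0(x)
\end{aligned}\right.
\end{equation}
for the velocity $u$ and the pressure $p$ of a viscous incompressible fluid filling $\R^3$.

Global weak solutions of finite energy go back to Leray \cite{Ler}, and strong solutions in scaling invariant spaces to Fujita and Kato \cite{FK,Kato}. The second line of work led to the theorem of Koch and Tataru \cite{KT} on small data in $BMO^{-1}=\FF2$. In larger spaces, small data can become large in a short time. Bourgain and Pavlovi\'c \cite{BP} proved this norm inflation in $\BB\infty$, and Deng and Yao \cite{DY} proved it in $\FF q(\R^3)$ for all $q>2$; see also Yoneda \cite{Yon}. Wang \cite{Wang} found it in the Besov spaces $\BB q$ with $1\le q\le2$ as well.

More recently, uniqueness has been shown to fail for solutions that are smooth at positive times. On the torus, Coiculescu and Palasek \cite{CP} gave a large datum in $BMO^{-1}$ with two such solutions, and Palasek \cite{Pal} obtained arbitrary norm growth from bounded data. Cheskidov, Dai and Palasek \cite{CDP} showed that every smooth periodic datum has a second solution. That solution is weak-$*$ continuous in $BMO^{-1}$, and its sup norm has the size $t^{-1/2}$ along a sequence $t\to0$. The closest result to ours is due to Chen, Liu and Yin \cite{CLY}. For $q>2$ they construct a \emph{dense set} of periodic data, each having two solutions in $C([0,T];\BB q)\cap L^{2,q}(0,T;L^\infty)$. Cheskidov and Hou \cite{CH} construct global periodic solutions, smooth for $t>0$, from data as rough as $H^{-1}$, and study their continuity in Besov and Triebel--Lizorkin spaces. For non-uniqueness in other classes see \cite{CL,Fuj,HQSZ}.

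These results suggest three questions. Does uniqueness in $C([0,T];\FF q)$ fail at \emph{every} datum? Which growth of $\|u(t)\|_{L^\infty}$ as $t\to0$ is needed for it to fail? What happens for $q<2$? We answer them on $\R^3$.

We first fix the function spaces. Let $\varphi\ge0$ be smooth, radial and supported in $\{1/2\le|\zeta|\le2\}$, with $\sum_{l\in\mathbb Z}\varphi(2^{-l}\zeta)=1$ for $\zeta\ne0$. Put $\Delta_l=\varphi(2^{-l}D)$.

\begin{definition}\label{def:spaces}
Consider tempered distributions with $f=\sum_l\Delta_lf$ in $\mathcal S'$. For $1\le q\le\infty$ and for $1<q<\infty$ respectively, the spaces $\BB q$ and $\FF q$ are given by the norms
\[
\|f\|_{\BB q}=\big\|(2^{-l}\|\Delta_lf\|_{L^\infty})_l\big\|_{\ell^q},\qquad
\|f\|_{\FF q}=\inf\big\|\,\|(2^{-l}f_l)_l\|_{\ell^q}\big\|_{L^\infty}.
\]
The infimum runs over all representations $f=\sum_l\Delta_lf_l$; see \cite{Tri,DY}.
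\end{definition}

Let $Y=L^2\cap L^\infty$, with $\|f\|_Y=\|f\|_{L^2}+\|f\|_{L^\infty}$. By the definitions and Bernstein's inequality,
\begin{equation}\label{emb}
Y\hookrightarrow\BB1\hookrightarrow\BB q\hookrightarrow\FF q\hookrightarrow\BB\infty ,
\end{equation}
with absolute constants. Let $H^\infty_\sigma$ be the set of divergence-free fields in $\bigcap_mH^m$. For a space $X$ in Definition \ref{def:spaces}, $X_\sigma$ denotes the closure of $H^\infty_\sigma$ in $X$. Finally, $\PP$ is the Leray projection.

\begin{definition}\label{def:sol}
A \emph{regular solution} on $[t_0,T]$ is a divergence-free field, belonging to $C^1([t_0,T];H^m)$ for all $m$, which satisfies $\partial_tu-\Delta u+\PP\diva(u\otimes u)=0$. A \emph{smooth solution} on $(0,T]$ is a field which is a regular solution on $[\tau,T]$ for every $\tau>0$. It has initial value $u_0$ if $u(t)\to u_0$ in $\mathcal S'$ as $t\to0$. A \emph{weight} is a nondecreasing function $\omega$ on $(0,\infty)$ with $\min\{1,t^{1/4}\}\le\omega(t)\le1$.
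\end{definition}

We use the following standard facts \cite{Kato,LR}.
\begin{itemize}
\item[(F1)] Each $u_0\in H^\infty_\sigma$ has a unique maximal regular solution, defined on $[0,T^*)$. If $T^*<\infty$, then $\|u(t)\|_{L^\infty}$ is unbounded as $t\uparrow T^*$. If $\|u_0\|_{L^3}$ is smaller than an absolute constant, then $T^*=\infty$.
\item[(F2)] If a regular solution satisfies $\|u(t)\|_Y\le M$ on $[\tau/2,T]$, then $\|u(t)\|_{H^m}\le C(m,\tau,T,M)$ on $[\tau,T]$.
\end{itemize}
Regular solutions satisfy $u=e^{t\Delta}u_0-\mathcal D(u\otimes u)$, where
\[
\mathcal DF(t)=\int_0^te^{(t-s)\Delta}\PP\diva F(s)\,ds .
\]
The bilinear estimate of \cite{KT} reads
\begin{equation}\label{KT}
\|\mathcal D(u\otimes v)\|_{\mathscr E_T}\le C\|u\|_{\mathscr E_T}\|v\|_{\mathscr E_T},
\end{equation}
with $C$ independent of $T$ and
\[
\|u\|_{\mathscr E_T}=\sup_{0<t<T}t^{1/2}\|u(t)\|_{L^\infty}
+\sup_{x,\ 0<r^2<T}\Big(\frac1{|B_r(x)|}\int_0^{r^2}\!\!\int_{B_r(x)}|u|^2\Big)^{1/2}.
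\]

In our main theorem, the datum $u_0$ and the flow $V$ are unrelated to each other.

\begin{theorem}\label{thm:main}
Let $X=\FF q(\R^3)$ with $2<q<\infty$, or $X=\BB q(\R^3)$ with $2<q\le\infty$. Let $\omega$ be a weight such that
\begin{equation}\label{div}
\int_0^1\omega(t)^2\,\frac{dt}t=\infty .
\end{equation}
Let $u_0\in X_\sigma$, let $V$ be a regular solution on $[0,T]$, and let $\delta>0$. Then there is a smooth solution $u$ on $(0,T]$ with the following properties.
\begin{itemize}
\item[\rm(i)] $u\in C([0,T];X)$, $u(0)=u_0$, and $\sup_t\|u(t)-V(t)\|_X\le\|u_0-V(0)\|_X+\delta$.
\item[\rm(ii)] $\|u(t)-V(t)\|_{L^2\cap L^\infty}\le\delta\,\omega(t)\,t^{-1/2}$ for $0<t\le T$.
\item[\rm(iii)] $u$ is the limit in $C([0,T];X)$ of regular solutions on $[0,T]$, each of which satisfies {\rm(ii)}.
\item[\rm(iv)] If $u_0\in H^\infty_\sigma$, then $u$ is a weak solution of \eqref{NS} up to $t=0$, and for all $r>2$ and $2\le p<\infty$
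\[
u\in C([0,T];\BB r)\cap L^\infty(0,T;\BB2)\cap L^2(0,T;L^p).
\]
In particular $u\in L^\infty(0,T;BMO^{-1})$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be as in Theorem \ref{thm:main} and let $u_0\in X_\sigma$.
\begin{itemize}
\item[\rm(a)] There are infinitely many smooth solutions on $(0,\infty)$ with $u\in C([0,\infty);X)$ and $u(0)=u_0$.
\item[\rm(b)] For every $\delta>0$ there are $T<\delta$ and a smooth solution $u\in C([0,T];X)$ with $u(0)=u_0$ and $\|u(T)\|_{\BB\infty}\ge1/\delta$. The same lower bound holds for a regular solution with $\|u(0)-u_0\|_X\le\delta$.
\end{itemize}
\end{corollary}

The last sentence, with $u_0=0$, contains the theorem of \cite{DY}. The first part of (b) shows that the small datum in that theorem can be replaced by zero. Condition \eqref{div} cannot be weakened:

\begin{theorem}\label{thm:rate}
Let $X$ be as in Theorem \ref{thm:main}, let $u_0\in X_\sigma$ and $T>0$, and let $\omega$ be any weight. Consider the smooth solutions on $(0,T]$ with initial value $u_0$ for which
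\[
\|u(t)\|_{L^\infty}=O\big(\omega(t)\,t^{-1/2}\big)\qquad(t\to0).
\]
There are infinitely many of them if \eqref{div} holds, and there is at most one otherwise.
\end{theorem}

For instance, there are nonzero solutions with zero datum and $\|u(t)\|_{L^\infty}^2\le(t\log\frac1t\log\log\frac1t)^{-1}$ near $t=0$. There are none if $\log\log\frac1t$ is raised to a power greater than one. Our last result covers the remaining indices.

\begin{theorem}\label{thm:small}
Let $1<q<2$, $u_0\in H^\infty_\sigma$ and $\delta>0$. There are $T<\delta$ and a regular solution on $[0,T]$ with
\[
\|u(0)-u_0\|_{\BB1}\le\delta,\qquad\|u(T)\|_{\FF q}\ge1/\delta .
\]
Hence, for $1<q<\infty$, norm inflation from small data occurs in $\FF q(\R^3)$ if and only if $q\neq2$.
\end{theorem}

\begin{remark}
(1) The class $X_\sigma$ is the largest possible in Theorem \ref{thm:main}, because $u(t)\in H^\infty_\sigma$ tends to $u_0$ in $X$. At $q=2$ uniqueness holds in the corresponding class; see Miura \cite{Miu}, and \cite[Theorem 2]{CLY} for periodic Besov spaces. The uniqueness half of Theorem \ref{thm:rate} is a direct consequence of \eqref{KT}, and the new half is the other one. By weak--strong uniqueness, a solution that leaves the regular solution of a smooth datum is not a Leray--Hopf solution. Nothing is claimed here about the regularity problem.

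(2) Feeding a low mode by many high frequencies is the idea of \cite{BP}. Prescribing their stress through a rank-one decomposition and Mikado flows \cite{DS}, and repeating this at earlier and earlier times on shrinking supports, follows \cite{CP,Pal,CDP}. Palasek \cite{Pal} suggested that an arbitrary global solution could serve as the target. In \cite{CLY} each step is spread over many widely separated frequencies, and the remainder is measured with the weight $t^{1/4}$; both features appear below.

(3) What we add is a single step whose error bounds are uniform over all ways of distributing the amplitude among the frequencies $4^j$. This uniformity gives the exact rate. It rests on two points. The shear profile is a Riesz product of the kind used by Salem and Zygmund \cite{SZ}, so it stays bounded however many frequencies it contains. The quadratic response to this profile is then given, to leading order, by its square; see \eqref{Q} and \eqref{key}.
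\end{remark}

Section 2 defines the perturbation of the initial data and collects the lemmas about it. Section 3 estimates the two approximation terms and the remainder, and then proves the theorems.

\medskip\noindent\emph{Notations.} The letters $C,c$ denote positive absolute constants, and subscripts indicate further dependence. We write $\|\cdot\|_p$ for the $L^p$ norm, $\langle f\rangle$ for the mean of a periodic function, and $\partial_\xi=\xi\cdot\nabla$. For a matrix field, $(\diva F)_k=\sum_l\partial_lF_{kl}$. The set of smooth, compactly supported, symmetric matrix fields on $\R^3$ is $\mathcal R$. We put $N_j=4^j$.

\section{Construction of the initial perturbation}

Let $0\ne R\in\mathcal R$, and put $\rho=\|R\|_\infty^{1/2}$ and $\mu=|\supp R|>0$. We shall perturb the datum of a given solution by $\PP\diva(R+R')$, where
\begin{equation}\label{Rprime}
R'=\sum_{i=1}^6b_i(x)\,\Gamma(\eta_i\cdot x)\,(\xi_i\otimes\eta_i+\eta_i\otimes\xi_i),\qquad b_i(x)=a_i(x)\phi_i(\lambda x).
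\end{equation}
The ingredients are as follows.

\emph{Directions.} The $\xi_i$ are the six vectors $(e_k\pm e_l)/\sqrt2$ with $k<l$, and $\eta_i$ is the coordinate vector orthogonal to $e_k$ and $e_l$. The matrices $\xi_i\otimes\xi_i$ form a basis of the symmetric matrices, and their sum is $2\,\mathrm{Id}$. Thus $R=\sum_iL_i(R)\,\xi_i\otimes\xi_i$, where the $L_i$ are linear and $|L_i(R)|\le\Lambda|R|$ for an absolute $\Lambda$.

\emph{Amplitudes.} Take $\chi\in C_c^\infty$ with $0\le\chi\le1$, $\chi=1$ on $\supp R$ and $|\supp\chi|\le2\mu$. Set
\[
a_i=\chi\,\big(2\Lambda\rho^2+L_i(R)\big)^{1/2}\in C_c^\infty .
\]

\emph{Tubes.} On $\mathbb T^3=(\R/2\pi\mathbb Z)^3$ choose six disjoint closed geodesics with directions $\xi_i$; almost every choice of base points will do. Let $\phi_i\in C^\infty(\mathbb T^3)$ be a function of the distance to the $i$th geodesic, supported in a thin tube, with $\langle\phi_i^2\rangle=1$. Then $\partial_{\xi_i}\phi_i=0$. We take the tubes disjoint, with their union $\Omega$ filling at most $1/8$ of the torus. These functions are fixed once and for all, and $\lambda\ge1$ is a large parameter.

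\emph{Profile.} Let $J\ge1$. A sequence $\alpha=(\alpha_j)_{j\ge J}$ is \emph{$J$-admissible} if it is nonnegative and finitely supported, and $\sum\alpha_j^2=1$. For such a sequence define, for $z\in\R$,
\begin{equation}\label{riesz}
\Gamma(z)=\gamma\,\operatorname{Im}\prod_{j\ge J}\big(1+\mathrm i\,\alpha_j\cos N_jz\big),
\end{equation}
where $\gamma>0$ is chosen so that $\langle\Gamma^2\rangle=2$. We write $N=N_J$.

\begin{remark}\label{rem:obs}
(i) We have $\sum_ia_i^2\,\xi_i\otimes\xi_i=R+4\Lambda\rho^2\chi^2\,\mathrm{Id}$. Since $\PP$ annihilates gradients,
\begin{equation}\label{decomp}
\PP\diva R=\sum_i\PP\big(\xi_i\,\partial_{\xi_i}(a_i^2)\big).
\end{equation}
(ii) The $b_i$ have disjoint supports, $\|b_i\|_\infty\le C\rho$, and $\partial_{\xi_i}(b_i^2)=\phi_i^2(\lambda x)\,\partial_{\xi_i}(a_i^2)$.

(iii) All the $b_i$ are supported in the compact set $E=\{x\in\supp\chi:\lambda x\in\Omega\}$. As $\lambda\to\infty$, the functions $1_\Omega(\lambda\,\cdot)$ converge weak-$*$ to their mean. Hence $|E|\le\mu/2$ for large $\lambda$, which we assume from now on.
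\end{remark}

We recall the Bernstein inequalities \cite[Section 2.1]{BCD}. Let $f$ be a function on $\R$ or $\R^3$ with spectrum in $\{K/2\le|\zeta|\le2K\}$, and let $1\le p\le\infty$. Then $\|\nabla f\|_p\le CK\|f\|_p$ and $\|e^{t\Delta}f\|_p\le Ce^{-cK^2t}\|f\|_p$. On $\R^3$ we also have $\|\PP f\|_p\le C\|f\|_p$. With this constant $c$, define
\[
G(z,t)=e^{t\partial_z^2}\Gamma,\qquad G'=\partial_zG,\qquad\theta(t)=\tfrac12\langle G(\cdot,t)^2\rangle,\qquad g_\alpha(t)=\sum_j\alpha_jN_je^{-cN_j^2t}.
\]
Note that $\theta(0)=1$ and $0\le\theta\le1$.

\begin{lemma}\label{lem:profile}
The function $\Gamma$ is well defined, has period $2\pi/N$ and mean zero, and satisfies $\|\Gamma\|_\infty\le4$ and $\langle\Gamma\cos N_jz\rangle\ge\alpha_j/4$. We have $\Gamma=\sum_j\Gamma_j$, where $\|\Gamma_j\|_\infty\le4\alpha_j$ and the frequencies of $\Gamma_j$ are integers of modulus between $\frac23N_j$ and $\frac43N_j$. Moreover,
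\begin{gather}
\|G(t)\|_\infty\le Ce^{-cN^2t},\qquad\|G'(t)\|_\infty\le Cg_\alpha(t),\label{G}\\
g_\alpha(t)\le C\|\alpha\|_{\ell^\infty}t^{-1/2},\qquad g_\alpha(t)\le CN^{-1/2}t^{-3/4},\qquad\|g_\alpha\|_{L^2(0,\infty)}\le C.\label{g}
\end{gather}
\end{lemma}

\begin{proof}
Let $P_j$ be the product of the factors in \eqref{riesz} with index at most $j$, and let $P_{J-1}=1$. Then $|P_j|^2\le\prod(1+\alpha_k^2)\le e$. The frequencies of $P_{j-1}$ have the form $\sum_{J\le k<j}\epsilon_kN_k$ with $\epsilon_k\in\{0,\pm1\}$. Such a sum lies in $N\mathbb Z$, has modulus less than $N_j/3$, and vanishes only if all $\epsilon_k=0$. In particular $\langle P_{j-1}\rangle=1$.

The imaginary part $\Pi$ of the whole product is the sum of the functions
\[
\Pi_j=\operatorname{Im}(P_j-P_{j-1})=\alpha_j\cos(N_jz)\operatorname{Re}P_{j-1}.
\]
These have the stated frequencies, and $\|\Pi_j\|_\infty\le\sqrt e\,\alpha_j$. Also
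\[
\langle\Pi\cos N_jz\rangle=\alpha_j\langle\cos^2(N_jz)\operatorname{Re}P_{j-1}\rangle=\alpha_j/2 .
\]
By Bessel's inequality, $1/2\le\langle\Pi^2\rangle\le e$. So $\sqrt{2/e}\le\gamma\le2$, and the claims about $\Gamma$ follow with $\Gamma_j=\gamma\Pi_j$.

For $t\le N^{-2}$, the first bound in \eqref{G} follows from the maximum principle. For $t\ge N^{-2}$ we have $\|G(t)\|_\infty\le C\sum_{j\ge J}e^{-cN_j^2t}\le Ce^{-cN^2t}$. The second bound is Bernstein's inequality. For \eqref{g}, use $\sum_jN_je^{-cN_j^2t}\le Ct^{-1/2}$, then $e^{-cN_j^2t}\le C(N_j^2t)^{-3/4}$, and finally
\[
\int_0^\infty g_\alpha^2\,dt=\sum_{j,k}\frac{\alpha_j\alpha_kN_jN_k}{c(N_j^2+N_k^2)}\le C\sum_{j,k}\alpha_j\alpha_k4^{-|j-k|}\le C.\qedhere
\]
\end{proof}

The next lemma is the only place where \eqref{div} is used.

\begin{lemma}\label{lem:alpha}
Let $\omega$ be a weight satisfying \eqref{div}, let $0<\kappa<1$ and let $J\ge1$. There is a $J$-admissible $\alpha$ such that
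\[
\|\alpha\|_{\ell^r}\le\kappa^{1-2/r}\quad(2\le r\le\infty),\qquad g_\alpha(t)\le C\kappa\,\omega(t)\,t^{-1/2}\quad(t>0).
\]
\end{lemma}

\begin{proof}
Since $\omega$ is nondecreasing, \eqref{div} gives $\sum_{j\ge J}\omega(N_j^{-4})^2=\infty$. Hence there is a $J$-admissible sequence with $\alpha_j\le\kappa\,\omega(N_j^{-4})\le\kappa$. Interpolation between $\ell^2$ and $\ell^\infty$ gives the first bound.

If $N_j^{-4}\le t$, then $\alpha_j\le\kappa\omega(t)$, so these indices contribute at most $C\kappa\omega(t)t^{-1/2}$ to $g_\alpha(t)$. Other indices exist only when $t<1$. They contribute at most
\[
\kappa\sum_{N_j<t^{-1/4}}N_j\le2\kappa t^{-1/4}\le2\kappa\,\omega(t)t^{-1/2}.\qedhere
\]
\end{proof}

Errors in the initial data and errors in the solution will be measured, respectively, by
\[
\|f\|_*=\|Sf\|_2+\sum_{l\ge1}2^{-l/2}\|\Delta_lf\|_Y,\qquad
\|y\|_{\mathscr Y_T}=\sup_{0<t\le T}\big(t^{1/4}\|y(t)\|_Y+\|y(t)\|_{\BB1}\big),
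\]
where $S=\sum_{l\le0}\Delta_l$. Bernstein's inequalities give
\begin{equation}\label{star}
\|\PP f\|_*\le C\|f\|_*,\qquad\|f\|_{\BB1}\le C\|f\|_*\le C\|f\|_Y .
\end{equation}
The kernel of $e^{t\Delta}\PP\diva$ has $L^1$ norm $Ct^{-1/2}$ (see \cite{LR}), so
\begin{equation}\label{oseen}
\|e^{t\Delta}\PP\diva F\|_p\le Ct^{-1/2}\|F\|_p,\qquad1\le p\le\infty .
\end{equation}

\begin{lemma}\label{lem:lin}
We have $\|e^{t\Delta}f\|_{\mathscr Y_T}\le C_T\|f\|_*$ and $\|\mathcal DF\|_{\mathscr Y_T}\le C_T\sup_{0<t\le T}t^{3/4}\|F(t)\|_Y$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{star}, from $\|Sf\|_Y\le C\|Sf\|_2$, and from $t^{1/4}e^{-c4^lt}\le C2^{-l/2}$. For the second we use \eqref{oseen} and
\[
\|e^{t\Delta}\PP\diva F\|_{\BB1}\le C\sum_le^{-c4^lt}\|\Delta_lF\|_\infty\le C\|F\|_2+C\sum_{l\ge1}(4^lt)^{-1/8}\|F\|_\infty\le C(1+t^{-1/8})\|F\|_Y .
\]
It remains to note that $\int_0^t(t-s)^{-1/2}s^{-3/4}\,ds=Ct^{-1/4}$ and $\int_0^t(1+(t-s)^{-1/8})s^{-3/4}\,ds\le C_T$.
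\end{proof}

\begin{lemma}\label{lem:osc}
Let $h\in C_c^\infty(\R^3;\R^3)$ and $\nu\ge1$. Let $\Phi=\diva K$, where $K$ is smooth, $\|\Phi\|_\infty\le M$ and $\|K\|_\infty\le M/\nu$. Then
\[
\|\PP(h\Phi)\|_*\le C_hM\nu^{-1/2}.
\]
\end{lemma}

\begin{proof}
We have $h\Phi=\diva(h\otimes K)-(K\cdot\nabla)h$. Therefore $\|S(h\Phi)\|_2\le C_hM/\nu$, and $\|\Delta_l(h\Phi)\|_Y\le C_hM\min\{1,2^l/\nu\}$ for $l\ge1$. Sum over $l$ and use \eqref{star}.
\end{proof}

We apply this lemma in two cases, with $\Psi$ smooth and of mean zero in both. If $\Phi=\Psi(\eta_i\cdot x)$ and $\Psi$ has period $2\pi/N$, we take $K=\eta_i\int_0^{\eta_i\cdot x}\Psi$, $\nu=N$ and $M=2\pi\|\Psi\|_\infty$. If $\Phi=\Psi(\lambda x)$ with $\Psi$ defined on $\mathbb T^3$, we take $K=\lambda^{-1}(\nabla\Delta^{-1}\Psi)(\lambda x)$ and $\nu=\lambda$.

\begin{lemma}\label{lem:dense}
The set $\{\PP\diva R:R\in\mathcal R\}$ is dense in $H^\infty_\sigma$ for the norm of $Y$.
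\end{lemma}

\begin{proof}
Let $h\in H^\infty_\sigma$. The fields $h_k=\sum_{|l|\le k}\Delta_lh$ tend to $h$ in $H^2\hookrightarrow Y$. The symmetric matrix field $\Delta^{-1}(\nabla h_k+(\nabla h_k)^{\mathsf T})$ lies in $H^3$ and has divergence $h_k$. Approximate it in $H^3$ by elements of $\mathcal R$.
\end{proof}

\section{Analysis of ill-posedness}

Let $v$ be a regular solution on $[0,T]$, and let $u$ be the regular solution with datum $v(0)+\PP\diva(R+R')$. We shall show that the flow removes this perturbation almost at once. Write
\[
u=v+W+Q+y,
\]
where $y$ is a remainder and the first and second approximation terms are
\begin{align}
W&=\sum_i\diva(b_i\,G\,A_i),\qquad A_i=\xi_i\otimes\eta_i-\eta_i\otimes\xi_i,\label{W}\\
Q&=\sum_i\PP\diva\big(\tfrac12\,b_i^2\,G^2\,\xi_i\otimes\xi_i\big).\label{Q}
\end{align}
Here and below, in the $i$th term of a sum $G$ stands for $G(\eta_i\cdot x,t)$, so that $\partial_{\xi_i}G=0$. Both $W$ and $Q$ are divergence free and belong to $C^1([0,T];H^m)$ for every $m$.

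In Subsections 3.1--3.3, constants $C_a$ depend only on the functions $a_i$. Constants $C_b$ may also depend on $\lambda$, $v$ and $T$. \emph{None of them depends on $J$, $\alpha$ or $t$, or on the exponents $p$ and $r$.}

\subsection{Estimates for the first approximation term}

Put $\nabla_i^\perp=\xi_i\partial_{\eta_i}-\eta_i\partial_{\xi_i}$. Then
\begin{equation}\label{Wsplit}
W=\sum_i\big(b_i\,G'\,\xi_i+G\,\nabla_i^\perp b_i\big).
\end{equation}

\begin{lemma}\label{lem:W}
For $t\ge0$, $2\le p\le\infty$ and $1\le r\le\infty$,
\begin{align}
\|W(t)\|_p&\le C\rho\,\mu^{1/p}g_\alpha(t)+C_be^{-cN^2t},\label{W1}\\
\|W(t)\|_{\BB r}&\le C\rho\,\|\alpha\|_{\ell^r}+C_bN^{-1},\label{W2}\\
\|\PP\diva R'-W(0)\|_*&\le C_bN^{-1/2}.\label{W3}
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{W1} follows from \eqref{Wsplit}, \eqref{G} and Remark \ref{rem:obs}.

For \eqref{W2}, note that $2^{-l}\|\Delta_lW\|_\infty\le C\sum_i\|\Delta_l(b_iG)\|_\infty$. Fix $i$, write $b=b_i$, and let $G_j=(e^{t\partial_z^2}\Gamma_j)(\eta_i\cdot x)$. Then $\|G_j\|_\infty\le4\alpha_j$. Take $\beta\in C_c^\infty(B_1(0))$ with $0\le\beta\le1$ and $\beta=1$ on $B_{1/2}(0)$, and set $b^{(j)}=\beta(6D/N_j)b$.

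The product $b^{(j)}G_j$ is bounded by $C\rho\alpha_j$ and has spectrum in $\{N_j/2\le|\zeta|\le3N_j/2\}$. So $\Delta_l(b^{(j)}G_j)=0$ unless $|l-2j|\le2$. Consequently the sequence $\|\Delta_l\sum_jb^{(j)}G_j\|_\infty$ has $\ell^r$ norm at most $C\rho\|\alpha\|_{\ell^r}$.

For the rest we use $\sum_l\|\Delta_lf\|_\infty\le C\|\widehat f\|_1$. The function $G_j$ is a sum of at most $3N_j$ exponentials with coefficients bounded by $4$, and $\widehat b$ decreases rapidly. Hence
\[
\sum_l\big\|\Delta_l\big((b-b^{(j)})G_j\big)\big\|_\infty\le CN_j\int_{|\zeta|\ge N_j/12}|\widehat b|\,d\zeta\le C_bN_j^{-1}.
\]
Summing over $j\ge J$ gives \eqref{W2}.

Finally, since $W=\PP W$,
\[
\PP\diva R'-W(0)=2\sum_i\PP\diva\big(b_i\Gamma(\eta_i\cdot x)\,\eta_i\otimes\xi_i\big)=2\sum_i\PP\big(\eta_i\,\partial_{\xi_i}b_i\;\Gamma(\eta_i\cdot x)\big).
\]
Lemma \ref{lem:osc} now gives \eqref{W3}.
\end{proof}

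\subsection{Estimates for the second approximation term}

\begin{lemma}\label{lem:Q}
For $t\ge0$,
\begin{align}
\|Q(t)\|_Y&\le C_be^{-cN^2t},\label{Q1}\\
\|Q(t)-\theta(t)\PP\diva R\|_*&\le C_a\lambda^{-1/2}+C_bN^{-1/2}.\label{Q2}
\end{align}
\end{lemma}

\begin{proof}
We have $Q=\PP f$ with $f=\frac12\sum_i\xi_i\,\partial_{\xi_i}(b_i^2)\,G^2$. Taking the divergence does not differentiate $G$:
\[
\diva f=\tfrac12\sum_i\partial_{\xi_i}^2(b_i^2)\,G^2 .
\]
The kernel of $\nabla\Delta^{-1}$ is $O(|x|^{-2})$. Since $\PP f=f-\nabla\Delta^{-1}\diva f$, we get
\[
\|Q\|_Y\le\|f\|_Y+C\big(\|\diva f\|_1+\|\diva f\|_\infty\big)\le C_b\|G(t)\|_\infty^2 .
\]
With \eqref{G} this proves \eqref{Q1}. Next, by \eqref{decomp} and Remark \ref{rem:obs}(ii),
\[
Q-\theta\,\PP\diva R=\sum_i\PP\Big(\xi_i\,\partial_{\xi_i}(b_i^2)\big(\tfrac12G^2-\theta\big)\Big)+\theta\sum_i\PP\Big(\xi_i\,\partial_{\xi_i}(a_i^2)\big(\phi_i^2(\lambda x)-1\big)\Big).
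\]
As a function of $z$, $\frac12G^2-\theta$ has mean zero and period $2\pi/N$, and it is bounded by $9$. Also $\langle\phi_i^2-1\rangle=0$. The two cases of Lemma \ref{lem:osc} give \eqref{Q2}.
\end{proof}

The term $Q$ is designed to cancel the leading self-interaction of $W$.

\begin{lemma}\label{lem:res}
The field $U=v+W+Q$ satisfies $\partial_tU-\Delta U+\PP\diva(U\otimes U)=\PP\diva F$, where
\[
\|F(t)\|_Y\le C_bN^{-1/2}t^{-3/4},\qquad0<t\le T .
\]
\end{lemma}

\begin{proof}
Because $G$ solves the heat equation,
\begin{equation}\label{key}
(\partial_t-\partial_z^2)\big(\tfrac12G^2\big)=-(G')^2 .
\end{equation}
Therefore
\begin{align*}
(\partial_t-\Delta)(b_iG)&=-2G'\,\partial_{\eta_i}b_i-G\,\Delta b_i,\\
(\partial_t-\Delta)\big(\tfrac12b_i^2G^2\big)&=-b_i^2(G')^2-2GG'\,\partial_{\eta_i}(b_i^2)-\tfrac12G^2\Delta(b_i^2).
\end{align*}
The six terms of \eqref{Wsplit} have disjoint supports, so
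\[
W\otimes W=\sum_i\Big(b_i^2(G')^2\,\xi_i\otimes\xi_i+b_iGG'\big(\xi_i\otimes\nabla_i^\perp b_i+\nabla_i^\perp b_i\otimes\xi_i\big)+G^2\,\nabla_i^\perp b_i\otimes\nabla_i^\perp b_i\Big).
\]
The terms containing $(G')^2$ cancel. The equation thus holds with $F=F_1+F_2+F_3$, where
\begin{align*}
F_1&=-\sum_i\big(2G'\,\partial_{\eta_i}b_i+G\,\Delta b_i\big)A_i,\\
F_2&=\sum_i\Big(b_iGG'\big(\xi_i\otimes\nabla_i^\perp b_i+\nabla_i^\perp b_i\otimes\xi_i\big)+G^2\,\nabla_i^\perp b_i\otimes\nabla_i^\perp b_i\\
&\hspace{4cm}-\big(2GG'\,\partial_{\eta_i}(b_i^2)+\tfrac12G^2\Delta(b_i^2)\big)\xi_i\otimes\xi_i\Big),\\
F_3&=v\otimes(W+Q)+(W+Q)\otimes v+W\otimes Q+Q\otimes W+Q\otimes Q .
\end{align*}
No term contains more than one factor $G'$ or $W$, and $\|G\|_\infty\le4$. By \eqref{G}, \eqref{W1} and \eqref{Q1},
\[
\|F(t)\|_Y\le C_b\big(g_\alpha(t)+e^{-cN^2t}\big).
\]
We conclude by \eqref{g} and $e^{-cN^2t}\le C(N^2t)^{-3/4}$.
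\end{proof}

\subsection{Estimates for the remainder}

In the next lemma it is essential that $\sigma$ does not depend on $Z$.

\begin{lemma}\label{lem:stab}
There is an absolute constant $c_0>0$ with the following property. For each regular solution $v$ on $[0,T]$ and each $\eps>0$ there is $\sigma>0$ for which the following holds. Let $Z\in\bigcap_mC^1([0,T];H^m)$ be divergence free, and suppose that $U=v+Z$ satisfies $\partial_tU-\Delta U+\PP\diva(U\otimes U)=\PP\diva F$. Let $y_0\in H^\infty_\sigma$, and assume
\[
t^{1/2}\|Z(t)\|_\infty\le c_0,\qquad t^{3/4}\|F(t)\|_Y\le\sigma\quad(0<t\le T),\qquad\|y_0\|_*\le\sigma .
\]
Then the regular solution $u$ with datum $U(0)+y_0$ exists on $[0,T]$, and $\|u-U\|_{\mathscr Y_T}\le\eps$.
\end{lemma}

\begin{proof}
Let $T^*$ be the lifespan of $u$. For $t<T^*$ with $t\le T$, the difference $y=u-U$ satisfies
\begin{equation}\label{yeq}
y=e^{t\Delta}y_0-\mathcal D\big(F+U\otimes y+y\otimes U+y\otimes y\big).
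\end{equation}
For $L\ge1$ put $m(t)=\sup_{0<s\le t}s^{1/4}e^{-Ls}\|y(s)\|_Y$. This function is continuous, and $m(0+)=0$. Splitting the integral at $t/2$ shows that
\[
t^{1/4}\int_0^t(t-s)^{-1/2}e^{-L(t-s)}s^{-1/4}\,ds\le CL^{-1/2}.
\]
Also $t^{1/4}\int_0^t(t-s)^{-1/2}s^{-3/4}\,ds=C$ and $\int_0^t(t-s)^{-1/2}s^{-1/2}\,ds=\pi$. Using \eqref{oseen}, Lemma \ref{lem:lin} and $\|f\otimes y\|_Y\le\|f\|_\infty\|y\|_Y$, we obtain
\[
m(t)\le C_T\sigma+C_1\Big(c_0+L^{-1/2}\sup_{[0,T]}\|v\|_\infty\Big)m(t)+C_1T^{1/4}e^{LT}m(t)^2,
\]
where $C_1$ is absolute. Fix $c_0=1/(8C_1)$, and choose $L$ so that $C_1L^{-1/2}\sup\|v\|_\infty\le1/8$. Let $\sigma$ be so small that $2C_T\sigma\,C_1T^{1/4}e^{LT}\le1/8$.

Then $m(t)\le2C_T\sigma$ implies $m(t)\le\frac85C_T\sigma$. By continuity, $m(t)\le2C_T\sigma$ throughout. Hence $u$ is bounded away from $t=0$, and $T^*>T$ by (F1).

The matrix field in \eqref{yeq} now has $Y$ norm at most $C_{v,T}\,\sigma\,t^{-3/4}$. Lemma \ref{lem:lin} gives $\|y\|_{\mathscr Y_T}\le C_{v,T}\,\sigma$, which is at most $\eps$ for small $\sigma$.
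\end{proof}

We collect the preceding estimates in one statement.

\begin{proposition}\label{prop:step}
There is an absolute constant $c_1>0$ with the following property. Let $v$ be a regular solution on $[0,T]$ and let $\eps>0$. Let $R\in\mathcal R$, $\rho=\|R\|_\infty^{1/2}$ and $\mu=|\supp R|$. Then there is $J_0$ such that, for all $J\ge J_0$ and all $J$-admissible $\alpha$ with $\rho\|\alpha\|_{\ell^\infty}\le c_1$, one can find $R'\in\mathcal R$, a function $\theta:[0,T]\to[0,1]$ with $\theta(0)=1$, and a regular solution $u$ on $[0,T]$ satisfying
\begin{gather}
u(0)=v(0)+\PP\diva(R+R'),\qquad\|R'\|_\infty\le C\rho,\qquad|\supp R'|\le\mu/2,\label{S1}\\
\|u(t)-v(t)\|_p\le C\rho\,\mu^{1/p}g_\alpha(t)+\eps t^{-1/4}\qquad(2\le p\le\infty,\ 0<t\le T),\label{S2}\\
\|u(t)-v(t)-\theta(t)\PP\diva R\|_{\BB r}\le C\rho\|\alpha\|_{\ell^r}+\eps\qquad(1\le r\le\infty,\ 0\le t\le T).\label{S3}
\end{gather}
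In particular, at $t=0$ the left side of \eqref{S3} is $\|\PP\diva R'\|_{\BB r}$.
\end{proposition}

\begin{proof}
If $R=0$, take $R'=0$, $\theta=1$ and $u=v$. Otherwise use the construction above. The bounds on $R'$ follow from Remark \ref{rem:obs} and $\|\Gamma\|_\infty\le4$.

Let $\sigma$ be given by Lemma \ref{lem:stab} for $v$ and $\eps/2$. Put $Z=W+Q$ and $y_0=\PP\diva(R+R')-Z(0)$. By \eqref{W3} and \eqref{Q2},
\[
\|y_0\|_*\le C_a\lambda^{-1/2}+C_bN^{-1/2}.
\]
By \eqref{W1}, \eqref{Q1}, \eqref{g} and Lemma \ref{lem:res},
\[
t^{1/2}\|Z(t)\|_\infty\le C_2\,\rho\|\alpha\|_{\ell^\infty}+C_bN^{-1},\qquad t^{3/4}\|F(t)\|_Y\le C_bN^{-1/2},
\]
with $C_2$ absolute. Set $c_1=c_0/(2C_2)$. Choose first $\lambda$ and then $J_0$ large. Then Lemma \ref{lem:stab} applies for every $\alpha$ in the statement, and it gives $u=v+W+Q+y$ with $\|y\|_{\mathscr Y_T}\le\eps/2$.

Estimate \eqref{S2} follows from \eqref{W1}, \eqref{Q1} and $e^{-cN^2t}\le CN^{-1/2}t^{-1/4}$. Estimate \eqref{S3} follows from \eqref{W2}, \eqref{Q2} and \eqref{star}, and extends to $t=0$ by continuity. In both estimates the additional errors are at most $C_a\lambda^{-1/2}+C_bN^{-1/2}$. This is less than $\eps/2$ if $\lambda$ and then $J_0$ were chosen large enough.
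\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $0<\eps<1$; it will be fixed in Step 3. For a weight and $0<t\le T$ we have
\begin{equation}\label{wt}
t^{-1/4}\le(1+T^{1/4})\,\omega(t)t^{-1/2}.
\end{equation}

\noindent\textbf{Step 1. The first solution.} By Lemma \ref{lem:dense} and \eqref{emb}, the fields $\PP\diva R$ are dense in $X_\sigma$. So we can write
\[
u_0=h+\sum_{n\ge1}\PP\diva M_n,\qquad h\in H^\infty_\sigma,\quad M_n\in\mathcal R,\quad\sum_{n\ge1}\|\PP\diva M_n\|_X\le\eps .
\]
If $u_0\in H^\infty_\sigma$, we take $h=u_0$ and $M_n=0$.

By Lemma \ref{lem:dense} there is $R_0\in\mathcal R$ for which $h+\PP\diva R_0-V(0)$ is as small as we wish in $Y$. Lemma \ref{lem:stab}, with $Z=0$ and $F=0$, then yields a regular solution $u^0$ on $[0,T]$ such that
\begin{equation}\label{start}
u^0(0)=h+\PP\diva R_0,\qquad\|u^0-V\|_{\mathscr Y_T}\le\eps .
\end{equation}
In particular,
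\begin{equation}\label{R0}
\|\PP\diva R_0\|_X\le\|u_0-V(0)\|_X+C\eps .
\end{equation}

\noindent\textbf{Step 2. Iteration.} Suppose that $u^n$ is a regular solution on $[0,T]$, that $R_n\in\mathcal R$, and that
\begin{equation}\label{ind}
u^n(0)=h+\sum_{k=1}^n\PP\diva M_k+\PP\diva R_n .
\end{equation}
Choose $0<t_n\le\min\{T,2^{-n}\}$, smaller than the times chosen earlier, so that
\begin{equation}\label{tn}
\|u^n(t)-u^n(0)\|_Y\le1\qquad(0\le t\le t_n).
\end{equation}
Put $\eps_n=2^{-n}\eps\,t_n^{1/2}$ and $q_n=\min\{q,2+\frac1{n+1}\}$.

Apply Proposition \ref{prop:step} with $v=u^n$, $R=M_{n+1}-R_n$ and tolerance $\eps_n/(4+4T^{1/4})$. Take $J=J_0$, and take $\alpha$ from Lemma \ref{lem:alpha}. Choose $\kappa$ so small that $\rho\kappa\le c_1$, and that $\rho(1+\mu^{1/2})\kappa$ and $\rho\kappa^{1-2/q_n}$ are small multiples of $\eps_n$. This is possible because $q_n>2$.

Call the resulting objects $u^{n+1}$, $R_{n+1}$ and $\theta_n$. Then \eqref{ind} holds for $n+1$. By \eqref{S2}, \eqref{S3} and \eqref{wt}, the difference $d_n=u^{n+1}-u^n$ satisfies
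\begin{gather}
\|d_n(t)\|_Y\le\eps_n\,\omega(t)t^{-1/2},\label{d1}\\
\|d_n(t)-\theta_n(t)\PP\diva(M_{n+1}-R_n)\|_{\BB{q_n}}\le\eps_n,\qquad\|\PP\diva R_{n+1}\|_{\BB{q_n}}\le\eps_n .\label{d2}
\end{gather}

\noindent\textbf{Step 3. Proof of (i)--(iii).} By \eqref{d2}, \eqref{R0} and \eqref{emb},
\begin{align*}
\sum_{n\ge0}\sup_t\|d_n(t)\|_X&\le\|\PP\diva R_0\|_X+\sum_{n\ge1}\|\PP\diva M_n\|_X+C\sum_{n\ge0}\eps_n\\
&\le\|u_0-V(0)\|_X+C\eps .
\end{align*}
So $u^n$ converges in $C([0,T];X)$ to a field $u$. By \eqref{ind} and \eqref{d2}, $u(0)=u_0$. By \eqref{start}, \eqref{wt} and \eqref{d1}, for every $n$,
\[
\|u^n(t)-V(t)\|_Y\le(3+T^{1/4})\,\eps\,\omega(t)t^{-1/2}.
\]
For small $\eps$ we obtain the inequalities in (i) and (ii), the latter for all $u^n$ and for $u$.

By \eqref{d1}, the sequence $u^n$ converges in $C([\tau,T];Y)$ for each $\tau>0$. By (F2) it is bounded in every $C([\tau,T];H^m)$, so by interpolation it converges in these spaces. Thus $u$ is a smooth solution on $(0,T]$.

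\medskip\noindent\textbf{Step 4. Proof of (iv).} Now $M_n=0$. Given $r>2$, we have $q_{n-1}\le r$ for large $n$. Then \eqref{d2} gives $\sup_t\|d_n(t)\|_{\BB r}\le\eps_n+\eps_{n-1}$. Hence $u\in C([0,T];\BB r)$.

Put $\rho_n=\|R_n\|_\infty^{1/2}$ and $\mu_n=|\supp R_n|$. By \eqref{S1}, $\rho_{n+1}^2\le C\rho_n$ and $\mu_{n+1}\le\mu_n/2$. Therefore
\[
\rho_n\le\bar\rho:=\max\{\rho_0,C\},\qquad\mu_n\le2^{-n}\mu_0 .
\]
By \eqref{S2} and \eqref{g},
\[
\|d_n\|_{L^2(0,T;L^p)}\le C\bar\rho\,(2^{-n}\mu_0)^{1/p}+C_T\eps_n .
\]
This is summable for $2\le p<\infty$, so $u^n\to u$ in $L^2(0,T;L^p)$. Let $\psi\in C_c^\infty([0,T)\times\R^3)$ be divergence free. Using $p=2$, we pass to the limit in the weak formulation for $u^n$ and find
\[
\int_0^T\!\!\int\big(u\cdot(\partial_t\psi+\Delta\psi)+u\otimes u:\nabla\psi\big)\,dx\,dt+\int u_0\cdot\psi(0)\,dx=0 .
\]

It remains to bound $u$ in $\BB2$. Use \eqref{S3} with $r=2$, where $\|\alpha\|_{\ell^2}=1$. At $t=0$ it shows that $\PP\diva R_n$, and hence $u^n(0)$, is bounded in $\BB2$ uniformly in $n$. It then shows the same for $d_n(t)$, uniformly in $n$ and $t$. By \eqref{d1}, $\|d_k(t)\|_Y\le2^{-k}$ for $t\ge t_k$. For $t_{n+1}\le t\le t_n$, write
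\[
u(t)=u^n(0)+\big(u^n(t)-u^n(0)\big)+d_n(t)+\sum_{k>n}d_k(t).
\]
By \eqref{tn} and \eqref{emb}, all four terms are bounded in $\BB2$ independently of $n$. For $t\ge t_0$ use $u=u^0+\sum_kd_k$ instead. This completes the proof.\qed

\subsection{Proofs of Corollary \ref{cor} and Theorem \ref{thm:rate}}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Fix $T>0$, an integer $K$, and a weight satisfying \eqref{div}, for example $\omega=1$. Lemma \ref{lem:stab}, with $v=Z=0$, provides regular solutions $V_1,\dots,V_K$ on $[0,T]$ with distinct data and with $\|V_k(T)\|_Y$ as small as we wish. They are pairwise distinct at some time $\tau\in(0,T]$.

Apply Theorem \ref{thm:main} to $u_0$ and each $V_k$, with $\delta$ small. By (ii), the $K$ solutions obtained are pairwise distinct at time $\tau$, and they are small in $Y\hookrightarrow L^3$ at time $T$. By (F1) they extend to $(0,\infty)$. Since $K$ is arbitrary, (a) follows.

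(b) Choose $V(0)\in H^\infty_\sigma$ with $\|V(0)\|_{\BB\infty}\ge3/\delta$. Then choose $T<\delta$ so that $V$ is regular on $[0,T]$ and $\|V(T)\|_{\BB\infty}\ge2/\delta$. Apply Theorem \ref{thm:main} with a tolerance so small that (ii) forces $\|u(T)-V(T)\|_{\BB\infty}\le1/\delta$. This proves the first claim, and (iii) gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Suppose that \eqref{div} holds. The solutions in the proof of Corollary \ref{cor}(a) satisfy $\|u(t)\|_\infty\le\|V_k(t)\|_\infty+\delta\,\omega(t)t^{-1/2}$. By \eqref{wt}, they belong to the stated class.

Suppose instead that the integral in \eqref{div} is finite. Then $\omega(0+)=0$. Any solution $u$ in the class lies in $L^2(0,T;L^\infty)$ and satisfies
\[
\|u\|_{\mathscr E_\tau}\le C_u\,\omega(\tau)+C_u\Big(\int_0^\tau\omega(t)^2\frac{dt}t\Big)^{1/2}\longrightarrow0\qquad(\tau\to0).
\]
Write Duhamel's formula on $[s,t]$ and let $s\to0$. The linear term tends to $e^{t\Delta}u_0$ in $\mathcal S'$, and the integral converges in $L^\infty$ by \eqref{oseen}. Hence $u=e^{t\Delta}u_0-\mathcal D(u\otimes u)$. For two such solutions, \eqref{KT} gives
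\[
\|u-\tilde u\|_{\mathscr E_\tau}\le C\big(\|u\|_{\mathscr E_\tau}+\|\tilde u\|_{\mathscr E_\tau}\big)\|u-\tilde u\|_{\mathscr E_\tau}.
\]
So $u=\tilde u$ on $(0,\tau)$ for small $\tau$, and then on $(0,T]$ by (F1).
\end{proof}

\subsection{Proof of Theorem \ref{thm:small}}

Here the Riesz product is used a second time, now to produce the target.

\begin{lemma}\label{lem:lower}
For $1<q<2$,
\[
\sup\big\{\|\PP\diva R\|_{\FF q}:R\in\mathcal R,\ \|R\|_\infty\le1\big\}=\infty .
\]
\end{lemma}

\begin{proof}
Let $q'$ be the conjugate exponent. Let $\Phi$ be a Schwartz field whose Fourier transform has compact support away from the origin. Definition \ref{def:spaces} and H\"older's inequality give
\begin{equation}\label{dual}
\Big|\int f\cdot\Phi\Big|\le\|f\|_{\FF q}\,\big\|\,\|(2^l\Delta_l\Phi)_l\|_{\ell^{q'}}\big\|_{L^1}.
\end{equation}
Fix a real Schwartz function $\beta$ with $\supp\widehat\beta\subset B_1(0)$, and fix $\chi\in C_c^\infty$ with $|\chi|\le1$ and $\int\chi\beta=1$. Let $\Gamma$ be the profile \eqref{riesz} with $\alpha_j=n^{-1/2}$ for $J\le j<J+n$. With sums taken over these $j$, define
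\[
R=\chi\,\Gamma(x_1)(e_1\otimes e_2+e_2\otimes e_1),\qquad
\psi=\beta\sum_jN_j^{-2}\cos N_jx_1,\qquad\Phi=(-\partial_2\psi,\partial_1\psi,0).
\]
Then $\|R\|_\infty\le C$ and $\diva\Phi=0$. Hence
\[
\int\PP\diva R\cdot\Phi=-\int\chi\,\Gamma(x_1)(\partial_1^2-\partial_2^2)\psi=\int\chi\beta\,\Gamma(x_1)\sum_j\cos N_jx_1\,dx+O(N_J^{-1}).
\]
For fixed $n$, the function $\Gamma(z)\sum_j\cos N_jz$ is a fixed periodic function evaluated at $N_Jz$. By Lemma \ref{lem:profile}, its mean is at least $\sqrt n/4$. So the integral above is at least $\sqrt n/5$ for large $J$.

The $j$th term $\Phi_j$ of $\Phi$ is bounded by $CN_j^{-1}(1+|x|)^{-4}$ and has spectrum in $\{||\zeta|-N_j|\le1\}$. Thus $\Delta_l\Phi_j=0$ unless $|l-2j|\le2$, and in that case $2^l|\Delta_l\Phi_j|\le C(1+|x|)^{-4}$. The last factor in \eqref{dual} is therefore at most $Cn^{1/q'}$. We conclude that $\|\PP\diva R\|_{\FF q}\ge c\,n^{1/q-1/2}$, which is unbounded in $n$.
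\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Let $C$ be the constant in \eqref{S3}. By Lemma \ref{lem:lower} and homogeneity, there is $R\in\mathcal R$ with
\[
\rho=\|R\|_\infty^{1/2}\le\min\{c_1,\delta/(2C)\},\qquad\|u_0-\PP\diva R\|_{\FF q}\ge3/\delta .
\]
Let $v$ be the regular solution with datum $u_0-\PP\diva R$. Choose $T<\delta$ within its lifespan so that $\|v(T)\|_{\FF q}\ge2/\delta$.

Apply Proposition \ref{prop:step} with $\eps\le\delta/2$ and with the sequence whose only nonzero entry is $\alpha_J=1$. Then $u(0)=u_0+\PP\diva R'$, and \eqref{S3} with $r=1$ gives $\|u(0)-u_0\|_{\BB1}\le\delta$. By \eqref{S2} and \eqref{g},
\[
\|u(T)-v(T)\|_Y\le C\rho(1+\mu^{1/2})N_J^{-1/2}T^{-3/4}+2\eps T^{-1/4}.
\]
Take $\eps$ small and then $J$ large. By \eqref{emb}, $\|u(T)\|_{\FF q}\ge1/\delta$.

With $u_0=0$ and \eqref{emb}, this is norm inflation for $1<q<2$. Corollary \ref{cor}(b) gives it for $q>2$. For $q=2$ it is excluded by the Koch--Tataru theorem, under which solutions with small data stay small in $BMO^{-1}$ \cite{KT,LR}.
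\end{proof}

\end{document}
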